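\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\RP}{\mathbb{RP}}\newcommand{\Pp}{\mathbb P}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gap}{\operatorname{gap}}\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\fa}{\mathfrak a}\newcommand{\eps}{\varepsilon}

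\title{Smooth actions of lattices in $\SL(n,\R)$\\ on compact $n$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify, up to finite index, the $C^\infty$ actions of lattices in $\SL(n,\R)$, $n\ge3$, on closed connected $n$-manifolds. Such an action is trivial, comes from a connected group locally isomorphic to $\SL(n,\R)$, or is obtained from affine tori by blow-ups and the insertion of disks and tubes. This is the classification conjectured by Fisher and Melnick, which Rodriguez Hertz and Wang proved for real-analytic actions. The lattice may be nonuniform and no invariant measure is assumed. The main new tool is a cocycle superrigidity theorem with a continuous transfer map.
\end{abstract}

\section*{Introduction}

Fix $n\ge3$. Put $G=\SL(n,\R)$, $V=\R^n$, $S=S^{n-1}$ and $\ell(\gamma,\theta)=\log|\gamma\theta|$. Let $\Gamma<G$ be a lattice acting by $C^\infty$ diffeomorphisms on a closed connected $n$-manifold $M$.

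A \emph{projective hypersurface} is the image of a smooth map $e:S\to M$ that embeds $S$ or $\RP^{n-1}$ and is equivariant for a finite-index subgroup of $\Gamma$. It is \emph{standard} or \emph{dual} according as $\gamma$ acts on $S$ through $\gamma$ or $\gamma^{-T}$. A \emph{collar} is a covering of a neighborhood of the hypersurface by $S\times(-\epsilon,\epsilon)$, with deck group trivial or generated by $(\theta,t)\mapsto(-\theta,\pm t)$. The model action on a collar is
\begin{equation}\label{eq:model}
 \gamma(\theta,t)=\Bigl(\frac{\gamma\theta}{|\gamma\theta|},\ \Phi^B_{\ell(\gamma,\theta)}(t)\Bigr),\qquad B(0)=0,\tag{$*$}
\end{equation}
where $\Phi^B$ is the flow of a smooth field $B(t)\partial_t$. As in \cite{FM}, a \emph{$G$-tube} is $S\times[-1,1]$ with this formula, for a field vanishing at both endpoints. A \emph{$G$-disk} is a closed disk on which $G$ acts linearly near the center and by this formula elsewhere.

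\begin{maintheorem}[Smooth classification]\label{thm:A}
After passing to a finite-index subgroup of $\Gamma$, and possibly composing with $\gamma\mapsto\gamma^{-T}$, one of the following holds.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The action is trivial.
\item The action extends to a $C^\infty$ action on $M$ of a connected Lie group locally isomorphic to $G$. This group is $G$ itself unless $M$ covers the flag manifold of $\R^3$ or $\operatorname{Gr}_2(\R^4)$.
\item A conjugate of $\Gamma$ has finite index in $\SL(n,\Z)$, and there is a nonempty invariant open set $T\subset M$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $T$ has finitely many components. Each is equivariantly $C^\infty$ diffeomorphic to the complement of a finite invariant set in $\T^n$ or $\T^n/\{\pm I\}$, where $\Gamma$ acts affinely with the standard linear part.
\item $\partial T$ is a finite union of projective hypersurfaces, each with a $C^\infty$ collar of the form \eqref{eq:model}. On a side lying in $T$, the affine coordinate centered at the puncture is $r(t)\theta$, where $r'/r=1/B$.
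\item On $M\setminus T$ the action extends smoothly to $G$. Each component of $M\setminus T$ is a projective hypersurface, a $G$-disk, a $G$-tube, or the quotient of a $G$-tube by a free involution.
\end{enumerate}
\end{enumerate}
\end{maintheorem}

This is Conjecture~3.6 of Fisher and Melnick \cite{FM}, with the qualifications about finite index and finite quotients that also appear in the analytic theorem \cite{RHW}. The field $B$ may be flat at a zero, and inside a tube its zero set may be any closed set.

\begin{maincorollary}\label{cor:B}
Suppose that the action has infinite image.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\Gamma$ is not commensurable with a conjugate of $\SL(n,\Z)$, for example if it is cocompact, then \textup{(2)} holds.
\item If the action preserves a smooth positive density, then \textup{(3)} holds, $M\setminus T$ is a finite union of projective hypersurfaces, and $B'(0)=n$ on each. If moreover $M=\T^n$, a finite-index subgroup acts affinely in suitable smooth coordinates.
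\end{enumerate}
\end{maincorollary}

Part (ii) confirms the picture of volume-preserving actions proposed in \cite[\S1]{BRHW24}. It also shows that volume-preserving actions on $\T^n$ with infinite image contain an Anosov element, as asked there.

\subsection*{Historical background}

\paragraph{Lower dimensions.}
Brown, Fisher and Hurtado proved that actions in dimension less than $n-1$ have finite image \cite{BFH}. Brown, Rodriguez Hertz and Wang showed that infinite actions in dimension $n-1$ are projective \cite{BRHW24}. They also found projective hypersurfaces inside certain actions in dimension $n$.

\paragraph{Dimension $n$.}
The first surgeries on tori are due to Katok and Lewis \cite{KL}. Fisher and Melnick added disks and tubes, classified the actions of $G$, and stated the conjecture \cite{FM}; see also \cite{Fisher}. For smooth actions, Lee treated the volume-preserving case with a dominated splitting \cite{Lee}. Brown and Lee obtained a measurable torus model from positive entropy \cite{BL}.

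\paragraph{Analytic actions.}
The closest earlier result is the analytic classification of Rodriguez Hertz and Wang \cite{RHW}; see also \cite{RHW2}. Their charts are produced by proving convergence of formal series, and are propagated by analytic continuation. Neither step is available for smooth maps. For one case, that of an invariant measure with a measurable invariant metric, Lee and Miller have since found a smooth replacement \cite{LM}, which we use. Our charts are $C^\infty$. We do not reprove that they are analytic when the action is.

\paragraph{Borrowed ideas.}
From \cite{RHW} we take recurrence under a vector stabilizer, the assembly of polynomials from their restrictions to hyperplanes, the ordering of disjoint hypersurfaces, and the treatment of ends in Section~\ref{sec:assembly}. Lemma~\ref{lem:lln} adapts an argument of Chaika and Eskin \cite{CE}. The use of incidence at infinity goes back to Mostow and Tits, and Lemma~\ref{lem:H1}(a) follows the rationality argument of Margulis \cite{Margulis}. Continuous forms of superrigidity under other hypotheses are due to Feres and Labourie \cite{FL}. Generating a Lie group action from Lyapunov flows is a theme of \cite{SV}. Lemma~\ref{lem:jets} uses interpolation as in Journ\'e \cite{Journe}, Proposition~\ref{prop:collar} is in the spirit of Stowe \cite{Stowe}, and Section~\ref{sec:reg} uses the section theorem of \cite{HPS}.

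\subsection*{Organization of the proof}
Part~I shows that a rank $n$ bundle which is measurably standard or dual over every parabolic-invariant measure is continuously so. Part~II shows that $TM$ satisfies this hypothesis except along projective hypersurfaces. Part~III replaces $TM$ by a bundle $\cT$ that satisfies it everywhere. Part~IV proves that the resulting frame of $\cT$ is smooth and flat, and deduces Theorem~\ref{thm:A}.

\section*{Part I. Continuous cocycle superrigidity}

\section{Conventions and statement}

Let $A=\exp\fa$ be the positive diagonal group, $N$ the upper unitriangular group, and $\fa^+$ the closed positive chamber. Write $\eps_i$ for the diagonal entries and $\varrho_j=\eps_j-\eps_{j+1}$. Put
\[
 a_t=\operatorname{diag}(e^t,e^{-t/(n-1)},\dots,e^{-t/(n-1)}),\qquad H=\operatorname{Stab}_G(e_1),\qquad Q=\{a_t\}H .
\]
The \emph{suspension} of a $\Gamma$-space $Y$ is $(G\times Y)/\Gamma$, where $(g,y)\sim(g\gamma^{-1},\gamma y)$. Every probability on a suspension is assumed to project to Haar measure on $G/\Gamma$.

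Fix a right-invariant Riemannian metric on $G$ and a Dirichlet domain $\cF$. Write $g=k(g)[g]$ with $k(g)\in\cF$ and $[g]\in\Gamma$, and put $\hgt g=d(k(g),1)$. By \cite{LMR}, word length satisfies
\begin{equation}\label{eq:word}
 \bigl|[g'][g]^{-1}\bigr|\le C\bigl(1+d(g,g')+\hgt g+\hgt g'\bigr).
\end{equation}
The function $\hgt$ has an exponential moment on $\cF$ \cite[Theorem~5.3]{dLS}. Hence $\hgt(e^ag)=o(|a|)$ on $\fa$ for almost every $g$.

Let $\Pp$ be a probability on $G$ with a smooth, compactly supported, right $\operatorname{SO}(n)$-invariant density. An $o(|a|)$ estimate depending on a point $x$ holds \emph{uniformly in probability} if the following is true. For each $\epsilon>0$ there is $T$ such that, for every $x$, the error is at most $\epsilon|a|$ for all $|a|\ge T$, with $\Pp$-probability at least $1-\epsilon$.

We use three groups of standard facts.
\begin{enumerate}[label=(R\arabic*)]
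\item Suppose a group generated by unipotent one-parameter subgroups preserves a probability. By Poincar\'e recurrence, every measurable equivariant map to a Grassmannian of a representation takes values in the fixed set. The $H$-invariant subspaces of $V$ are $0$, $\R e_1$ and $V$. The commutant of $H$ is $\R$, and $V\not\simeq V^*$ as $H$-modules. In particular, a measurable $f:V\setminus0\to\PGL(V)$ with $f(\gamma v)=\gamma f(v)\gamma^{-1}$ is trivial: consider $gf(g^{-1}e_1)g^{-1}$ on $G/\Gamma$.
\item $\Gamma$ is finitely presented, has property (T), acts minimally on $S$, and satisfies $H^1(\Gamma,V)=0$. In an ergodic probability-preserving $G$-action, every unbounded subgroup is ergodic \cite{Margulis,Zimmer}.
\item A measurable function that is a polynomial of degree at most $k$ on almost every line in each coordinate direction is a polynomial. Since $n\ge3$, so is a function on $V$ with this property on almost every linear hyperplane. A polynomial of bounded degree is controlled on a ball by its values on any subset of definite relative measure (Remez).
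\end{enumerate}

Let $\cT$ be a $\Gamma$-equivariant vector bundle of rank $n$ over $Y$, and $\mu$ an $AN$-invariant probability on the suspension. Call $\cT$ \emph{standard over $\mu$} if there are measurable isomorphisms $E_z:V\to\cT_z$ with $p\circ E_z=E_{pz}\circ p$ up to scalars, for $p\in AN$. Call it \emph{dual over $\mu$} if the same holds with $p^{-T}$ acting on $V$.

\begin{theorem}\label{thm:cont}
Let $Y$ be a compact connected metric $\Gamma$-space and $\cT$ a continuous equivariant bundle of rank $n$. Suppose that $\cT$ is standard or dual over each ergodic $AN$-invariant probability. Then there is a continuous field of isomorphisms $E_x:V\to\cT_x$, defined up to scalars, such that
\[
 \gamma\circ E_x=E_{\gamma x}\circ\sigma(\gamma)\qquad(x\in Y,\ \gamma\in\Gamma)
\]
up to scalars. Here either $\sigma(\gamma)=\gamma$ throughout or $\sigma(\gamma)=\gamma^{-T}$ throughout.
\end{theorem}

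\section{A uniform law of large numbers}

\begin{lemma}\label{lem:lln}
Let $Y$ be a compact metric $\Gamma$-space and $c:\Gamma\times Y\to\R$ a continuous additive cocycle. Let $a\in\fa^+$ be regular. Suppose that the induced cocycle of $e^a$ has mean at most $\kappa$ for every ergodic $AN$-invariant probability. Then $c([e^{ka}g],y)\le\kappa k+o(k)$ uniformly in probability.
\end{lemma}
\begin{proof}
Let $\varphi$ be the induced cocycle of $e^a$ minus $\kappa$. By \eqref{eq:word} it belongs to $\mathcal B=L^1(\cF;C(Y))$. If a probability is invariant under $e^a$ and $N$, its $A$-translates give $\varphi$ the same mean, by the cocycle identity. Averaging over $A$ shows that this mean is nonpositive.

Let $\mathcal C\subset\mathcal B$ be the convex cone generated by the nonpositive functions and by the functions $\psi\circ e^a-\psi$ and $\psi\circ u-\psi$. Here $u\in N$, and $\psi$ is bounded and Lipschitz along $G$-orbits; such $\psi$ are dense. A functional that is nonpositive on $\mathcal C$ is a positive measure invariant under $e^a$ and $N$. Its projection is absolutely continuous, hence a multiple of Haar measure. By Hahn--Banach, $\varphi\in\overline{\mathcal C}$.

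An error of small $\mathcal B$-norm is controlled, uniformly in $y$, by the maximal ergodic theorem on $G/\Gamma$. The functions $\psi\circ e^a-\psi$ have bounded Birkhoff sums. It remains to treat
\[
 h_j(g)=\psi(ue^{ja}g,y)-\psi(e^{ja}g,y).
\]
For $j<k$, substitute $g\mapsto e^{-ka}u^{-1}e^{ka}g$ in the first term of $\int h_kh_j\,d\Pp$. This changes $\Pp$ by $O(e^{-ck})$ and $h_j$ by $O(e^{-c(k-j)})$. Thus $\int h_jh_k\,d\Pp=O(e^{-c(k-j)})$, and $\sum_{j<k}h_j$ has second moment $O(k)$, uniformly in $y$. Chebyshev's inequality along the squares finishes the proof.
\end{proof}

By \eqref{eq:word} and a finite net of directions, estimates obtained for all regular $a$ extend to $o(|a|)$ estimates on all of $\fa^+$.

\section{The boundary map at a given point}

\begin{lemma}\label{lem:coll}
Let $\phi:\RP^{n-1}\to\RP^{n-1}$ be measurable. Suppose that it sends almost every collinear triple to a collinear triple, and that the preimage of every hyperplane is null. Then $\phi$ agrees almost everywhere with a projective transformation.
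\end{lemma}
\begin{proof}
Almost every triple has non-collinear image. Hence almost every complete quadrangle goes to a complete quadrangle, and almost every harmonic quadruple goes to a harmonic quadruple. On a typical line, send a typical point and its image to infinity. Then $\phi$ satisfies Jensen's equation almost everywhere, so it is affine. Thus $\phi$ is projective on almost every line, and therefore rational \cite[Theorem~3.4.4]{Zimmer}. The closure of its image contains the line through any two of its generic points, so $\phi$ is dominant. A local diffeomorphism preserving lines is projective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
\emph{Step 1: singular values.}
For a linear map $D$ and a complete flag $\xi$, let $J_k(D,\xi)$ be the logarithmic Jacobian of $D$ on $\xi_k$. Put $I_k=2J_k-J_{k-1}-J_{k+1}$. Let $\gap_k(D)$ be the logarithm of the ratio of the $k$th and $(k+1)$st singular values. Fix $x\in Y$, and let $D_a$ be the action of $[e^ag]$ on $\cT_x$.

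Consider an ergodic $AN$-invariant probability on the suspension of the flag bundle. By (R1) it is carried by the image under $E_z$ of the unique $N$-fixed flag. So the mean of $I_k$ for $e^a$ is $\varrho_k(a)$ for all $k$, or $\varrho_{n-k}(a)$ for all $k$. On the bundle of pairs of flags, the two flags coincide for the same reason.

Apply Lemma~\ref{lem:lln} on these two bundles. For a uniformly distributed flag $\xi$, the probability that $J_k(D,\xi)\le\log\|\Lambda^kD\|-s$ is at most $Ce^{-cs}$. Hence, uniformly in probability on $\fa^+$,
\begin{align}
 \gap_k(D_a)&\ge\min(\varrho_k,\varrho_{n-k})(a)-o(|a|),\label{eq:g1}\\
 \gap_k(D_a)+\gap_{n-k}(D_a)&=(\varrho_k+\varrho_{n-k})(a)+o(|a|),\label{eq:g2}\\
 J_k(D_a,\xi)&=\log\|\Lambda^kD_a\|+o(|a|)\quad\text{for each fixed }\xi.\label{eq:g3}
\end{align}
Translating $g$ by the Weyl group gives the same estimates in the other chambers.

\emph{Step 2: slow flags.}
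The \emph{slow space} attached to $\gap_k(D_a)$ is the span of the $n-k$ least expanded singular directions. When $a$ moves by a bounded amount, it moves by at most $\exp(-\gap_k(D_a)+o(|a|))$. So the slow spaces converge in the interior of each chamber $C$ to a flag $\Xi_x(g,C)$.

Write $\Xi_x(g)$ for the positive chamber. It is unchanged when $g$ is multiplied on the left by a lower triangular matrix, and $\Xi_{\gamma x}(g\gamma^{-1})=\gamma\,\Xi_x(g)$. By uniformity, $x\mapsto\Xi_x$ is continuous for convergence in measure. By \eqref{eq:g3}, $\Xi_x(g)$ is almost surely transverse to any fixed flag. The flags of $C$ and $-C$ depend on cosets of $g$ for opposite Borel subgroups. By Fubini they are almost surely transverse.

\emph{Step 3: crossing a wall.}
Let $C,C'$ share a wall of type $j$, and let $b$ lie in its relative interior. For $k\notin\{j,n-j\}$, \eqref{eq:g1} gives $\gap_k(D_{tb})\ge ct$. If $j\ne n-j$, then \eqref{eq:g2} gives this inequality along a sequence $t\to\infty$ for at least one $k\in\{j,n-j\}$.

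For any such $k$, the gap is at least $c't$ on the arcs of radius $t|b|$ from $tb$ to the middle of $C$ and of $C'$. Near $tb$ this follows from \eqref{eq:word}, and elsewhere from \eqref{eq:g1}. The corresponding slow spaces therefore have the same limit. Thus $\Xi_x(g,C)$ and $\Xi_x(g,C')$ differ in at most one component.

Any two chambers lie on a minimal gallery from one of them to its opposite. The image of this gallery joins transverse flags and is no longer, so it is minimal. Hence $C\mapsto\Xi_x(g,C)$ is an isomorphism onto an apartment. It either preserves types or reverses them.

Which case occurs is invariant under the Weyl group acting on $g$. It can also be read from one pair of chambers adjacent along a wall of type $1$. Since $n\ge3$, some root group fixes such a pair. The alternative is thus invariant under all root groups, and is almost everywhere constant in $g$. By continuity in measure it is locally constant in $x$, hence constant. After composing with inverse transpose, assume that types are preserved.

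\emph{Step 4: conclusion.}
The line of $\Xi_x(g)$ now depends only on $g^{-1}\R e_n$, and its two-plane only on $g^{-1}\langle e_{n-1},e_n\rangle$. Lemma~\ref{lem:coll} shows that the line map is induced by an isomorphism $E_x$, unique up to scalars. Equivariance follows from that of $\Xi$. If $x_i\to x$, every projective limit of the $E_{x_i}$ induces almost everywhere the same map as $E_x$, so it equals $E_x$.
\end{proof}

\section*{Part II. Local description of suspension measures}

\section{Statement and quoted results}

From now on the action on $M$ has infinite image. We set aside the case where $M$ is a smooth equivariant finite cover of the flag manifold of $\R^3$ or of $\operatorname{Gr}_2(\R^4)$. In that case $\Gamma$ acts through the group of all lifts of elements of $G$, which has finitely many components, and Theorem~\ref{thm:A}(2) holds.

\begin{theorem}\label{thm:meas}
Each ergodic $AN$-invariant probability $\mu$ on the suspension of $M$ is of one of the following kinds.
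\begin{enumerate}[label=\textup{(\alph*)}]
\item It is $G$-invariant, $TM$ is standard or dual over it, and the sum of its fiberwise exponents is zero.
\item Its stabilizer has identity component $Q$, $TM$ is standard over it, and the sum of its exponents is $-n\eps_1$. Or the dual statement holds, with a hyperplane stabilizer and sum $n\eps_n$.
\item It is carried by the suspension of finitely many projective hypersurfaces.
\end{enumerate}
\end{theorem}

Put $\beta_j=\eps_j-\eps_1$ for $2\le j\le n$, and let $u_\beta(s)$ denote the root groups. We quote five results, all valid for $C^\infty$ actions. Those stated for the full minimal parabolic apply after averaging over its finite component group.
\begin{enumerate}[label=(Q\arabic*)]
\item If a root $\beta$ is not positively proportional to a fiberwise exponent, then $u_\beta$ preserves $\mu$ \cite[Proposition~5.1]{BRHW22}.
\item If the stabilizer of $\mu$ has codimension $n$, then $M$ is a smooth equivariant finite cover of the corresponding flag variety \cite[Theorem~4.6]{BRHW24}.
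\item Suppose that the stabilizer has identity component $Q$, and that the exponents are $c\beta_2,\dots,c\beta_n,q\eps_1$ with $c>0$. If $q>0$, then (c) holds \cite[Theorem~4.7]{BRHW24}. That theorem gives $C^r$ hypersurfaces for every finite $r$; by minimality they do not depend on $r$.
\item In the same setting, suppose that the fiberwise entropy vanishes. Then for each $\beta=\beta_j$ and almost every $z$ there is a smooth curve $\phi_z$ in the fiberwise $\beta$-Lyapunov manifold of $z$, with $\phi_z(0)=z$ and $\phi_z'(0)\ne0$. The leafwise measure of $\mu$ along the total $\beta$-Lyapunov leaf is the image of Lebesgue measure under $s\mapsto u_\beta(s)\phi_z(s)$. See \cite[Proposition~7.2(3) and the proof of Proposition~7.4]{BRHW24}.
\item If a group with property (T) acts smoothly on $M$, preserving a Borel probability and a Riemannian metric defined almost everywhere, then it preserves a smooth metric \cite[Theorem~1.4]{LM}.
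\end{enumerate}

Suppose that $\mu$ is $G$-invariant. By cocycle superrigidity \cite{Zimmer,FMar}, either (a) holds or there is a measurable invariant metric. In the second case (Q5) puts the image of $\Gamma$ in a compact Lie group of dimension at most $n(n+1)/2<n^2-1$. The image is then finite by Margulis's theorem, contrary to assumption.

Otherwise the stabilizer is parabolic, of codimension at most $n$ by (Q1). Codimension $n$ occurs only for the two varieties set aside. So, up to duality, the identity component is $Q$. The Weyl group of $H$ permutes the rays of the $\beta_j$, and $2(n-1)>n$. Hence the exponents are as in (Q3). It remains to treat $q\le0$, which we assume for the rest of Part~II.

\section{A second action of $G$}

\begin{lemma}\label{lem:F}
There are a probability-preserving $\Gamma$-space $Y$ and a measurable equivariant map $F:Y\times(V\setminus0)\to M$ with the following properties.
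\begin{enumerate}[label=\textup{(\roman*)}]
\item The map $(g,y)\mapsto(g,F(y,g^{-1}e_1))$ identifies the suspension of $Y$ with $\mu$.
\item Along almost every affine line, $F(y,\cdot)$ agrees almost everywhere with a smooth curve whose velocity is almost everywhere nonzero.
\item There are automorphisms $\psi_t$ of the $\Gamma$-space $Y$ with $F(\psi_ty,e^{-t}v)=F(y,v)$. They describe the original action of $a_t$ as $(g,y)\mapsto(a_tg,\psi_ty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $a_1$ has no positive fiberwise exponent, so its fiberwise entropy is zero. Every nonzero exponent is positive at $a_{-1}$. By the product formula \cite{BRHW23}, all coarse fiberwise entropies vanish. So (Q4) applies. Moreover, for each $a\in A$ some conull set meets every fiberwise stable manifold of $a$ at most once.

For $\beta=\beta_j$ put $x_\beta(s)z=u_\beta(s)\phi_z(s)$. By (Q4) this is a measure-preserving flow modulo null sets, and $A$ conjugates it as it conjugates $u_\beta$. For the other roots put $x_\beta=u_\beta$.

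Two roots that are not opposite are both negative on some $a\in A$. The corresponding Steinberg commutator relator preserves $\mu$, fixes the base, and moves each point within its $a$-stable leaf. So it is the identity almost everywhere. The only further relation needed to present $G$ is multiplicativity of the diagonal elements for a single root \cite{Steinberg}. It holds for $\eps_2-\eps_3$, because both root groups lie in $H$.

We obtain a measure-preserving $G$-action, continuous in big-cell coordinates. It covers the action on $G/\Gamma$ and agrees with the original action on $H$. It is therefore the suspension of a $\Gamma$-space $Y$ \cite{Zimmer}. The $M$-coordinate of $(g,y)$ is left $H$-invariant, so it has the form $F(y,g^{-1}e_1)$. Since $(u_{\beta_j}(s)g)^{-1}e_1=g^{-1}e_1-sg^{-1}e_j$, the curves $\phi_z$ give (ii).

The old and new actions of $a_t$ conjugate all the flows $x_\beta$ in the same way. Their ratio commutes with the new action and fixes the base. This gives (iii).
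\end{proof}

\begin{lemma}[Approximate jets]\label{lem:jets}
Let $f:\R^d\to\R^D$ be measurable, and agree almost everywhere with a smooth curve on almost every coordinate line. For almost every $v$ there is a formal series $J_v$ whose truncations $J_v^k$ satisfy
\[
 f(v+\rho u)-J_v^k(\rho u)=o(\rho^k),\qquad DJ_{v+\rho u}(0)-DJ^k_v(\rho u)=o(\rho^{k-1}).
\]
Both estimates hold in measure, for $u$ in any bounded set, as $\rho\to0$.
\end{lemma}
\begin{proof}
Let $K$ be the set of points at which the $d$ coordinate curves take the value of $f$ and have $C^{k+2}$ norm at most $C$ on a unit interval. These sets exhaust a conull set. Let $v$ be a density point of $K$.

In each coordinate choose $k+2$ random nodes, from separated subintervals of an interval of size $\rho$ about $v$. Adjoin the coordinates of a random point $v+\rho u$. With probability tending to one, the whole resulting grid lies in $K$. Interpolate in one variable at a time. This gives a polynomial $P_\rho$ of bounded degree that is within $O(\rho^{k+2})$ of $f$, outside a subset of relative measure $o(1)$.

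By (R3), $P_\rho-P_{\rho/2}=O(\rho^{k+2})$ on the ball of radius $\rho$. Summing over dyadic scales gives the first estimate. For the second, take a density point of a set on which the first is uniform. The polynomials at $v$ and $v+\rho u$ then agree to $o(\rho^k)$ on a definite part of a ball of radius $\rho$. Apply (R3).
\end{proof}

Embed $M$ in a Euclidean space, and let $\dot F(y,v):V\to T_{F(y,v)}M$ be the approximate derivative. It is nonzero by Lemma~\ref{lem:F}(ii). By (R1), its kernel is $0$ or $\R v$. By (iii) and ergodicity, the same case holds almost everywhere.

Suppose that the kernel is $0$, and put $E_z=\dot F(y,g^{-1}e_1)g^{-1}$. In these frames $h\in H$ acts by $h$. By (iii), $a_t$ acts by $e^{-t}a_t$. This is case (b) of Theorem~\ref{thm:meas}.

\section{The case of radial kernel}

Assume now that $\dot F(y,v)v=0$. We prove (c). It suffices to treat each ergodic component of $Y$. Indeed, $\mu$ is then an integral of $AN$-invariant measures as in (c), and it is ergodic. So let $Y$ be ergodic. We use only the new action.

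\emph{Step 1: $F(y,\cdot)$ is constant on rays.}
For $g\in\cF$ and $v=g^{-1}e_1$ put $\delta_s(g,y)=d(F(y,v),F(y,e^sv))$. By the second estimate of Lemma~\ref{lem:jets}, almost every $J_v$ is formally constant on rays. By the first, $\delta_s/s^k\to0$ in measure for every $k$.

The group $H$ contains $\SL(2,\Z)\ltimes\Z^2$. Its action on the suspension has a spectral gap, by relative property (T) and ergodicity of $\Z^2$. So a set of measure $\epsilon/2$ can be moved to meet any set of measure $1/2$ by a word of length $O(\log(2/\epsilon))$.

Let $\epsilon$ be the measure of $\{\delta_s>s^{k/2}\}$. Half of this set has height $O(\log(2/\epsilon))$. For small $s$, the points of bounded height with $\delta_s\le s^k$ have measure at least $1/2$. Along $H$, the function $\log\delta_s$ changes by at most a constant times the word length in \eqref{eq:word}. Hence $s^{-k/2}\le(2/\epsilon)^{C}$, with $C$ independent of $k$.

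For large $k$ this gives $\int\delta_s=O(s^2)$. By equivariance the same bound holds over any bounded subset of $G$. A fixed dilation is a product of $O(1/s)$ dilations by $e^s$, so it does not change $F$. We obtain measurable maps $e_y:S\to M$ with $e_{\gamma y}=\gamma e_y\gamma^{-1}$.

\emph{Step 2: $e_y$ is smooth.}
For $z=(g,y)$ with $g\in\cF$, put $f_z(u)=F(y,g^{-1}(1,u))$. With $\gamma_t=[a_tg]$, $z_t=a_tz$ and $\lambda=e^{-n/(n-1)}$, we have
\[
 \gamma_tf_z(u)=f_{z_t}(\lambda^tu).
\]
Let $P_z$ be the approximate Taylor polynomial of degree $k$ of $f_z$ at $0$, in exponential coordinates on $M$. These jets are equivariant. The logarithm of their size has integrable increments along the orbit, so it is $o(t)$.

For integer $t$, put $G_t(u)=\gamma_t^{-1}P_{z_t}(\lambda^tu)$. We have $|\gamma_t|=O(t)$, so $\gamma_t^{-1}$ has $C^{r+1}$ norm at most $e^{C_rt}$, with $C_r$ independent of $k$. On bounded sets, $G_{t+1}-G_t$ therefore has $C^r$ norm at most $e^{C_r't+o(t)}\lambda^{kt}$. For $k$ large, $G_t$ converges in $C^r$. Since $a_t$ preserves the measure, Lemma~\ref{lem:jets} also gives $G_t\to f_z$ in measure. Thus $e_y$ is $C^\infty$ on almost every hemisphere, and hence on $S$.

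\emph{Step 3: the images are embedded and disjoint.}
Let $\nu$ be the law of $e_y$ in $C^\infty(S,M)$. For almost every $(g,e,e')$, recurrence of $a_t$ gives elements $\gamma_i=[a_{t_i}g]$ with $(\gamma_ie\gamma_i^{-1},\gamma_ie'\gamma_i^{-1})\to(e,e')$. Moreover $\gamma_i\theta\to\pm g^{-1}e_1$, according to the sign of the first coordinate of $g\theta$. Letting $g$ vary has three consequences.
\begin{itemize}
\item If $De$ is singular at one point, it is singular everywhere. So $e$ is an immersion.
\item An equality $e(\theta)=e(\theta')$ with $\theta'\ne\pm\theta$ would contradict uniform local injectivity near $e$. If $e(\theta)=e(-\theta)$ for one $\theta$, then $e$ is even.
\item If the images of $e$ and $e'$ meet, then $e'=e$ or $e'=e\circ(-I)$.
\end{itemize}

\emph{Step 4: $\nu$ has an atom.}
Suppose not. Fix a collar of a typical $e_0$ in the support, and a small neighborhood $\mathcal U$ of $e_0$. Members of $\mathcal U$ lift to graphs in the collar, and almost every two are disjoint.

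Let $d(e,e')$ be the $\nu$-mass of the maps that lift between these two graphs, counted with their number of lifts. By Step~3, $d$ is additive along the order. It is positive for almost every pair. So $d(e,e')=|t(e)-t(e')|$ for an essentially injective function $t:\mathcal U\to\R$.

Each $\gamma$ preserves $d$ locally on $\mathcal U\cap\gamma^{-1}\mathcal U$, and so acts locally by $t\mapsto\pm t+c$. The orbit relation on $\mathcal U$ thus embeds in that of a countable solvable group, and is amenable. This is impossible for a nonatomic ergodic probability-preserving action of a group with property (T) \cite{Zimmer81}.

Hence $\nu$ is carried by a finite orbit. This proves Theorem~\ref{thm:meas}.\qed

\section*{Part III. Collars and the modified tangent bundle}

\section{Cocycles over the sphere}

Let $\cL^s$ be the trivial line bundle on $S$, on which $\gamma$ acts by $|\gamma\theta|^s$. Let $\cE$ be $\cL^s$ or $TS\otimes\cL^s$.

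\begin{lemma}\label{lem:H1}
The following hold for $m$ sufficiently large, and for $m=\infty$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $X$ is a measurable section of $\cE$ and $\gamma X-X$ is $C^m$ for all $\gamma$, then $X$ is $C^m$.
\item $H^1(\Gamma,C^m(S))=\R\ell$. If $a_1$ contracts $\cE_{e_1}$, then $H^0$ and $H^1$ with coefficients in $C^m(\cE)$ vanish.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $X_g$ be the section $gX$ written in the chart $u\mapsto(1,u)$, with a translation-invariant trivialization. Let $Q^-$ be the transpose of $Q$; it acts affinely on this chart.

The difference $Y_t=X_g-a_{-t}X_{k(a_tg)}$ is a translate of $\gamma X-X$ with $\gamma=[a_tg]$, so it is $C^m$. On bounded sets, the $m$th derivative of $Y_{t+1}-Y_t$ is at most $e^{Ct+o(t)}\lambda^{mt}$. For large $m$, $Y_t$ thus converges in $C^m$ modulo polynomials of degree less than $m$. Put $R_g=X_g-\lim Y_t$, a measurable function modulo such polynomials.

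By construction $R_g$ is right $\Gamma$-invariant. It is left $Q^-$-equivariant by the same estimate, since $a_tpa_{-t}$ is bounded for $p\in Q^-$.

Consider an $m$th divided difference of a component of $R_g$, at fixed nodes on the $j$th axis. An element of $\ker\beta_j$ multiplies this function of $g\Gamma$ by a character. By recurrence and ergodicity, the function is constant. Equivariance under translations shows that, on almost every line in this direction, the class of $R_g$ modulo polynomials is translation invariant. Hence $R_g$ is a polynomial of degree at most $m$ on these lines. By (R3) it is a polynomial, and $X_g$ is $C^m$.

(b) By (a) it suffices to work with measurable sections. If $a_1$ contracts $\cE_{e_1}$, an invariant section vanishes by recurrence. A cocycle $c$ then has the primitive
\[
 X(\theta)=\lim_{t\to\infty}\bigl(\gamma_t^{-1}c(\gamma_t)\bigr)(\theta),\qquad \gamma_t=[a_{-t}g],\quad\theta=g^{-1}e_1/|g^{-1}e_1| .
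\]
The increments decay exponentially. The limit depends only on $\theta$, because $a_{-t}pa_t$ is bounded for $p\in Q$.

A scalar cocycle corresponds to a real cocycle of $Q$ over $G/\Gamma$. Let $U$ be the unipotent radical of $Q$. The translation representation on $L^2(G/\Gamma\times\R)$ has almost invariant vectors, so relative property (T) gives a $U$-fixed vector. Its fiberwise median trivializes the cocycle on $U$. As $U$ is normal and ergodic, what remains is a character of $Q$, and this corresponds to a multiple of $\ell$. This measurable statement is also proved in \cite{RHW}. Finally, $\ell$ is not a coboundary, as one sees at an attracting fixed point.
\end{proof}

Fix a finite presentation of $\Gamma$. Let $d^0$ and $d^1$ be the associated coboundary operators, with coefficients in $\mathcal V=C^m(TS)\oplus C^m(S)$. Let $\mathcal V_0$ be a complement to the constants.

\begin{lemma}\label{lem:closed}
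For large $m$ there is a bounded operator $h$ from $1$-cochains to $\mathcal V_0$ with two properties: $hd^0$ is invertible on $\mathcal V_0$, and $(h,d^1)$ has closed range and kernel $\R\ell$.
\end{lemma}
\begin{proof}
Choose finitely many $\gamma_j$, of the form $[a_tg]$, and a partition of unity $\chi_j$ on $S$, such that $\|D\gamma_j\|^m(1+\|D\gamma_j^{-1}\|)\le\frac12$ on the support of $\chi_j$. Put $\mathsf TX=\sum\chi_j\,\gamma_j^{-1}X$. Then
\[
 \|\mathsf TX\|_m\le\tfrac12\|X\|_m+C\|X\|_{m-1},
\]
so $I-\mathsf T$ is Fredholm of index zero. It equals $hd^0$, where $hc=\sum\chi_j\gamma_j^{-1}c(\gamma_j)$. We claim that
\begin{equation}\label{eq:semi}
 \|c\|_m\le C\bigl(\|hc\|_m+\|d^1c\|_m+\|c\|_{m-1}\bigr).
\end{equation}
Given this, a finite-rank change of $h$ makes $hd^0$ invertible on $\mathcal V_0$ and $h\ell=0$. The lemma then follows from Lemma~\ref{lem:H1}.

Suppose that \eqref{eq:semi} fails for the summand $\cE=TS$ or $\cL^0$. Take a violating sequence of norm one, and points $\theta_i\to\theta$ where the $m$th derivatives are nearly maximal. Take limits of these derivatives at all points $\gamma\theta_i$, and transport them back to $\theta$. We get a nonzero closed cochain on the Cayley graph. It is the differential of a nonconstant function
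\[
 f:\Gamma\to\Sym^m(V/\R\theta)^*\otimes\cE_\theta,\qquad |f(s\gamma)-f(\gamma)|_\gamma\le C .
\]
Here $s$ is a generator, and $|\cdot|_\gamma$ is the norm after transport to $\gamma\theta$, with $\gamma$ acting on $V$ by $\gamma/|\gamma\theta|$.

For almost every $g$, $f([a_tg])$ converges to a polynomial $f_\Pi$ depending only on $\Pi=g^{-1}\langle e_2,\dots,e_n\rangle$. Let $v=g^{-1}e_n$. The increments of $f([e^ag])(v)$ are at most
\[
 \exp\bigl((m-1)(\eps_n-\eps_1)(a)+o(|a|)\bigr)
\]
on the whole of $\fa^+$. So the limit $f_\Pi(v)$ can also be computed along the ray $\eps_1=\dots=\eps_{n-1}$, where it depends only on $v$. By (R3), there is one homogeneous polynomial $P$ on $V$ with $P|_\Pi=f_\Pi|_\Pi$.

With probability at least $1/2$ we have $|f_\Pi-f(1)|\le C$, where $C$ is independent of $\theta$. By (R3), $|P-f(1)|\le C$. The same argument from any base point gives $|P-f(\gamma)|_\gamma\le C$ for all $\gamma$.

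In particular the derivative $\partial_\theta P$ is bounded in every norm $|\cdot|_\gamma$. For $v\in\Pi$ and $\gamma=[a_tg]$ this gives $|\partial_\theta P(v)|\le\lambda^{(m-2)t}e^{o(t)}$. So $P$ descends to $V/\R\theta$.

Thus $f-P$ is a bounded primitive of the limit cochain. Since $hc\to0$, it is fixed by the leading part of $\mathsf T$, which has norm at most $1/2$. It vanishes, and $f$ is constant. This is a contradiction.
\end{proof}

\section{A one-parameter reduction}

Let $\Sigma$ be a standard projective hypersurface; the dual case is the same. Pass to a finite-index subgroup for which its parametrization $e_0$ is equivariant and the sides of a collar are preserved. By Lemma~\ref{lem:H1}, the normal bundle is $\cL^q$ for some $q\in\R$. Below, $m$ is large, and $c$ denotes a loss of derivatives that does not depend on $m$.

\begin{proposition}\label{prop:collar}
There are a $C^m$ collar and a smooth function $b$ with $b(0)=0$ such that each generator acts by
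\[
 \gamma(\theta,t)=\bigl(\gamma\theta+b(t)\eta_\gamma(\theta,t),\ \Phi^b_{\tau_\gamma(\theta,t)}(t)\bigr),\qquad\tau_\gamma(\theta,0)=\ell(\gamma,\theta),
\]
with $\eta_\gamma$ and $\tau_\gamma$ of class $C^{m-1}$. At each zero $t$ of $b$, the functions $\tau_\gamma(\cdot,t)$ form a cocycle cohomologous to a positive multiple of $\ell$. Every equivariant map $C^m$-close to $e_0$ has image $S\times\{t\}$ for a zero $t$ of $b$.
\end{proposition}
\begin{proof}
If $q\ne0$, take $b(t)=qt$. A hypersurface disjoint from $\Sigma$ and very near it is not invariant: apply an element with $|\gamma\theta|$ large at a point where $|t|$ is maximal (if $q>0$) or minimal (if $q<0$).

Let $q=0$. Since $H^1(\Gamma,C^\infty(TS))=0$, we may choose the collar so that $\partial_t$ is invariant along $\Sigma$. The generators act by $e\mapsto\gamma e\gamma^{-1}$ on the $C^m$ maps near $e_0$. In a chart modeled on $\mathcal V$, these are $C^\infty$ maps of Banach spaces. Put $\Delta(e)=(\gamma e\gamma^{-1}-e)_\gamma$, so that $D\Delta(e_0)=d^0$.

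By the implicit function theorem, $\{h\Delta=0\}$ is a smooth curve $e_t$ tangent to the constants. Take $(\theta,t)\mapsto e_t(\theta)$ as the collar. If there is a deck involution, choose the chart and $h$ to commute with it, treating its two eigenspaces separately.

Expand each relator as a telescoping sum and use the integral mean value formula. This gives $d^1_t\Delta(e_t)=0$, where $d^1_t$ is a smooth family of bounded operators and $d^1_0=d^1$. If $\Delta(e_t)=0$, then $d^1_t$ is the coboundary operator of the linearized action at $e_t$. Fix a functional $\omega$ with $\omega(\ell)=1$. By Lemma~\ref{lem:closed}, the operators $(h,d^1_t,\omega)$ are uniformly bounded below for small $t$.

The kernel of $(h,d^1_t)$ is nonzero for every small $t$. If $\Delta(e_t)\ne0$, it contains this vector, and the lower bound extends the assertion to limits of such $t$. If $\Delta(e_t)$ vanishes near $t$, then $\partial_te_t$ is invariant. The cocycle $\ell\,\partial_te_t$, corrected by a coboundary so as to lie in $\ker h$, is close to $\ell$ and lies in the kernel.

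There is thus a unique $\sigma(t)$ with $(h,d^1_t,\omega)\sigma(t)=(0,0,1)$. The lower bound and closed range, applied to difference quotients, show that $\sigma$ is smooth. We conclude that
\[
 \Delta(e_t)=b(t)\sigma(t),\qquad b(t)=\omega(\Delta(e_t)),\qquad\sigma(0)=\ell,\qquad b'(0)=0 .
\]
In the new coordinates, $\gamma(\theta,t)-(\gamma\theta,t)$ is $b(t)$ times a $C^{m-1}$ function. Also $\Phi^b_\tau(t)=t+b(t)\psi(\tau,t)$, with $\psi$ smooth and $\psi(\tau,0)=\tau$. This gives the formula.

Where $b\ne0$, the flow has no periodic orbit, so the times $\tau_\gamma$ sum to zero along each relator. This persists on the closure of $\{b\ne0\}$. In the interior of the zero set it holds because $\sigma(t)$ is a cocycle. Lemma~\ref{lem:H1} identifies the class, and its coefficient is close to one.
\end{proof}

Call $S\times\{t\}$ a \emph{level} if $b(t)=0$, and call the components of $\{b\ne0\}$ \emph{gaps}. For each $t$, map the cylinder $S\times\R$ to the collar by $(\theta,s)\mapsto(\theta,\Phi^b_s(t))$. The generators lift to the \emph{cylinder maps}
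\begin{equation}\label{eq:cyl}
 \gamma_t(\theta,s)=\bigl(\gamma\theta+b(t')\eta_\gamma(\theta,t'),\ s+\tau_\gamma(\theta,t')\bigr),\qquad t'=\Phi^b_s(t).
\end{equation}
These are $C^{m-1}$ in $(\theta,s,t)$. They satisfy the relations of $\Gamma$ on any bounded range of $s$, for $t$ near the levels. At a level they are conjugate to the linear action on $V\setminus0$.

Their derivatives at $s=0$ define an action on $\cT=TS\oplus\R$. Off the levels, identify $\cT$ with $TM$ by sending $\partial_s$ to $b\,\partial_t$. On each level,
\begin{equation}\label{eq:level}
 \cT\simeq S\times V,\quad\text{with $\gamma$ acting by }\gamma/|\gamma\theta| .
\end{equation}

\section{Finitely many collars suffice}

\begin{lemma}\label{lem:hyp}
Let $\hat\mu$ be an ergodic $Q$-invariant probability on the suspension of the bundle of hyperplanes in $TM$. If $a_1$ has negative Jacobian exponent on these hyperplanes, then $\hat\mu$ lies over finitely many standard projective hypersurfaces.
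\end{lemma}
\begin{proof}
The projection is $AN$-ergodic by Mautner's argument, so Theorem~\ref{thm:meas} applies. By (R1), a standard bundle has no $H$-invariant hyperplane, and a dual hypersurface carries no $Q$-invariant probability. In the remaining case the measure is $G$-invariant and $TM$ is dual. The unique $H$-invariant hyperplane then has Jacobian exponent $+1$.
\end{proof}

The image of an equivariant immersion $e:S\to M$ carries the $Q$-invariant probability obtained by lifting Haar measure through $g\mapsto e(g^{-1}e_1)$. Its tangential Jacobian exponent is $-n$. By Lemma~\ref{lem:hyp} and minimality, every level is therefore a $C^\infty$ projective hypersurface. By minimality again, distinct projective hypersurfaces are disjoint.

\begin{proposition}\label{prop:finite}
Every projective hypersurface is a level of one of finitely many collars.
\end{proposition}
\begin{proof}
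It suffices to treat standard hypersurfaces. The space $C^m(S,M)$ is separable, and $\Gamma$ has countably many finite-index subgroups. By Proposition~\ref{prop:collar}, countably many collars contain all these hypersurfaces as levels. Let $Z_j$ be the union of the levels in the $j$th collar.

If the assertion fails, choose $\Sigma_i$ outside $\Gamma Z_1\cup\dots\cup\Gamma Z_i$. Let $\mu_i$ be its probability, averaged over its $\Gamma$-orbit and lifted by the tangent hyperplanes. A weak limit is $Q$-invariant and has Jacobian exponent $-n$. By Lemma~\ref{lem:hyp} it gives positive mass to some $Z_j$.

For $i\ge j$, the measure $\mu_i$ gives no mass to $Z_j$. Over the $j$th collar it may therefore be lifted to the hyperplanes of $\cT$. Take a limit of these lifts and restrict it to $Z_j$. This gives a nonzero finite $H$-invariant measure on hyperplanes of $\cT|_{Z_j}$, which contradicts \eqref{eq:level} and (R1).
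\end{proof}

The union $Z$ of all projective hypersurfaces is thus compact. Replace $\Gamma$ by one finite-index subgroup that serves all these collars. Near each of its hypersurfaces, $Z$ is then the set of levels of the collar given by Proposition~\ref{prop:collar}.

Each level has arbitrarily small collars whose boundary components either miss $Z$ or are interior to $Z$. So we may cover $Z$ by finitely many closed collars that meet only along levels interior to $Z$. Glue their bundles along such levels by \eqref{eq:level}, and glue them to $TM$ over $W=M\setminus Z$. We obtain a continuous equivariant bundle $\cT$ on $M$.

By Theorem~\ref{thm:meas} and \eqref{eq:level}, $\cT$ is standard or dual over every ergodic $AN$-invariant probability. Its Jacobian exponent is $0$, $-n\eps_1$ or $n\eps_n$, hence nonpositive on $\fa^+$.

\section*{Part IV. Global classification}

\section{The frame is flat}

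Apply Theorem~\ref{thm:cont} to $\cT$. After composing with inverse transpose if necessary, we have a continuous frame $E_x:V\to\cT_x$. Normalize it to be unimodular, so that it is defined up to sign. Then
\begin{equation}\label{eq:frame}
 \gamma|_{\cT_x}=\pm\kappa(\gamma,x)\,E_{\gamma x}\,\gamma\,E_x^{-1},\qquad\kappa([e^ag],x)\le e^{o(|a|)}\quad(a\in\fa^+).
\end{equation}
The inequality holds uniformly in probability, by Lemma~\ref{lem:lln} applied to the Jacobian. By (R1), every hypersurface is standard, and $E$ is the identification \eqref{eq:level} on each level.

Give $W$ the metric of $\cT$. Using the coordinates $(\theta,s)$ in the gaps, choose charts $\psi_x$ from a ball of fixed radius in $\cT_x$ to $W$, with $D\psi_x(0)=I$. By \eqref{eq:cyl}, the generators and the changes of chart are uniformly $C^{m-1}$.

\begin{proposition}\label{prop:flat}
In these charts, $E$ is uniformly $C^{m-c}$. There is an atlas on $W$, with values in $V$, in which $E$ is scalar. Its transition maps are homotheties $z\mapsto az+v$, and each $\gamma$ is affine with linear part a multiple of $\gamma$.
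\end{proposition}
\begin{proof}
\emph{Step 1: integral hypersurfaces.}
Fix $x\in W$. For $a\in\fa^+$ put $\gamma=[e^ag]$ and $\delta_a=e^{\eps_n(a)}e^{-a}$. Thus $\delta_a$ is diagonal, has norm one, and fixes $e_n$. Define
\[
 L_a=D_x\gamma\,E_x\,g^{-1}\delta_a,\qquad\Psi_a=\gamma^{-1}\circ\psi_{\gamma x}\circ L_a .
\]
By \eqref{eq:frame}, $L_a=\pm\kappa e^{\eps_n(a)}E_{\gamma x}k(e^ag)^{-1}$. Hence $\|L_a\|\le e^{-c_0|a|}$ and $\|L_a\|\|L_a^{-1}\|\le e^{o(|a|)}$, for some $c_0>0$. For $|a-a'|\le1$, \eqref{eq:word} gives
\begin{equation}\label{eq:step}
 \Psi_{a'}^{-1}\Psi_a=\delta_{a-a'}+O(e^{-c_0|a|/2})
\end{equation}
in $C^{m-1}$ on bounded sets, once $|a|$ is large.

Along a ray these linear parts do not expand and the errors are summable. The maps $\Psi_a$ are therefore uniformly bounded in $C^{m-1}$ on bounded sets.

On the ray of $a_t$, $\delta_a$ is the identity on $\langle e_2,\dots,e_n\rangle$. So $\Psi_a(gw)$ converges in $C^{m-2}$ to an immersion $\varphi_{x,\Pi}(w)$ of $\Pi=g^{-1}\langle e_2,\dots,e_n\rangle$. With probability as close to one as we like, its norm on the unit ball has a bound independent of $x$. Call such $\Pi$ \emph{good for $x$}.

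Take times at which $k(e^ag)$ is bounded. By \eqref{eq:frame} and uniform continuity of $E$, the derivative $D\Psi_a(v)$ is then proportional to $E_{\Psi_a(v)}g^{-1}\delta_a(I+o(1))$. In the limit,
\begin{equation}\label{eq:int}
 D\varphi_{x,\Pi}(w)\ \text{is proportional to}\ E_{\varphi_{x,\Pi}(w)}|_\Pi .
\end{equation}

For $w\in g^{-1}\R e_n$, \eqref{eq:step} shows that $\Psi_a(gw)$ converges as $a\to\infty$ in the whole of $\fa^+$. Its value is $\gamma^{-1}\psi_{\gamma x}(D_x\gamma E_xw)$. Along the ray $\eps_1=\dots=\eps_{n-1}$, the limit is unchanged when $g$ is multiplied on the left by an element stabilizing $\R e_n$. So the $\varphi_{x,\Pi}$ are restrictions of one measurable map $\varphi_x$ on $V$.

By (R3), their Taylor polynomials of degree $k=m-3$ are restrictions of one polynomial $J_x$. It is bounded uniformly in $x$, and $DJ_x(0)=E_x$.

\emph{Step 2: $E$ is Lipschitz.}
Let $x,x'$ be at small distance $\rho$. Let $\Pi,\Pi'$ be good for $x,x'$ respectively, and make a definite angle. The two integral hypersurfaces meet within distance $O(\rho)$. By \eqref{eq:int}, $E_x$ and $E_{x'}$ agree up to $O(\rho)$ on the directions in $\Pi\cap\Pi'$. These directions fill most of $\RP^{n-1}$, so $E_x-E_{x'}=O(\rho)$.

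\emph{Step 3: higher regularity.}
Most $w$ lie in two good hyperplanes that make a definite angle. Apply \eqref{eq:int} to both. The two scalars agree, because $w$ is a common vector. So $E$ at $\varphi_x(w)$ is proportional to $DJ_x(w)+O(|w|^k)$. By Step~2 the same is true of $E$ at $J_x(w)$.

Thus, on most of every small ball about every $x$, $E$ agrees to order $k$ with the frame of the chart $J_x$. By (R3), the Taylor polynomials of these frames at nearby points satisfy Whitney's compatibility conditions. Hence $E$ is uniformly $C^{m-c}$, and its jet at $x$ is that of the frame of $J_x$.

The coframe $\vartheta=E^{-1}$ therefore satisfies $d\vartheta=\zeta\wedge\vartheta$ for a one-form $\zeta$. Differentiating gives $d\zeta=0$, since $n\ge3$. So $\vartheta$ is locally a multiple of some $dz$. A map with scalar derivative is a homothety, and the remaining assertions follow.
\end{proof}

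\section{Regularity along the hypersurfaces}\label{sec:reg}

At a level interior to $Z$, Proposition~\ref{prop:collar} already gives \eqref{eq:model} with $B=0$. We now treat the other levels.

\begin{proposition}\label{prop:upto}
The frame $E$ is $C^{m-c}$ near each level $\Sigma=S\times\{t_0\}$ of a collar.
\end{proposition}
\begin{proof}
Trivialize $\cT$ near $\Sigma$, extending \eqref{eq:level}. Write $E=\exp X$, where $X$ is continuous, takes values in $\mathfrak{sl}(V)$, and vanishes on $\Sigma$. Equivariance reads
\begin{equation}\label{eq:X}
 X(\gamma x)=\Ad(\gamma)X(x)+R_\gamma(x,X(x)),
\end{equation}
where $R_\gamma$ is $C^{m-c}$ and vanishes for $x\in\Sigma$.

\emph{Case $b'(t_0)\le0$.}
Fix $\theta$, a unit $X$, and a regular $a$. For almost every $g$ and large $t$, the element $\gamma=[e^{ta}g]$ contracts $S$ near $\theta$, has $|\gamma\theta|\ge1$, and makes $|\Ad(\gamma)X|$ as large as we like.

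Given $\delta>0$, compactness provides finitely many such $\gamma_i$ for which $\max_i|\Ad(\gamma_i)X|\ge|X|/\delta$ for all $X$. By Hahn--Banach there are linear maps $L_i$ with $\sum L_i\Ad(\gamma_i)=I$ and $\sum\|L_i\|\le C\delta$. A partition of unity in $\theta$ turns \eqref{eq:X} into
\[
 X(x)=\sum_iL_i(x)X(\gamma_ix)+R(x,X(x)),\qquad R(x,\cdot)=0\ \text{ for }x\in\Sigma .
\]
The normal derivative of $\gamma_i$ is $e^{b'(t_0)\tau_{\gamma_i}}$, which is bounded independently of $\delta$ on the support of $L_i$. Rescale $t$ to make the shear terms small. Near $\Sigma$, the $\gamma_i$ then have Lipschitz constants on these supports bounded independently of $\delta$.

For small $\delta$, the right side defines an operator that contracts the supremum norm near $X$. In its derivatives of order at most $m-c$, the coefficient of the top derivative is less than one. Its iterates on a smooth function thus converge to $X$ and remain bounded in $C^{m-c}$.

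The operator needs an invariant domain. On each side, end the domain on a level or inside a gap. In the second case, multiply the operator by a cutoff $\chi$ whose transition lies in that gap, and add $(1-\chi)X$. The added term is $C^{m-c}$ by Proposition~\ref{prop:flat}. Since gaps are invariant, the domain can be chosen to contain all the required images of the support of $\chi$.

\emph{Case $b'(t_0)>0$.}
The normal bundle of $\Sigma$ is $\cL^q$ with $q>0$. Take a $C^\infty$ collar of $\Sigma$. The successive obstructions to making the action formally equal to $(\theta,t)\mapsto(\gamma\theta,|\gamma\theta|^qt)$ lie in $H^1$ of $TS\otimes\cL^{-kq}$ and $\cL^{-kq}$, for $k\ge1$. They vanish by Lemma~\ref{lem:H1}. By Borel's lemma we may assume that the action differs from this model by flat terms.

On either side put $z=|t|^{1/q}\theta$. Use the frame $|z|\,\partial/\partial z_i$ of $\cT$, which is regular up to $\Sigma$. Then the remainder in \eqref{eq:X} is $O(|z|^\infty)$.

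There is a constant $C$ with the following property. For all $\theta$, all unit $X$ and all $K$, some $\gamma$ satisfies $|\gamma\theta|\le C$ and $|\Ad(\gamma)X|>K$. Indeed, by (R1) some unipotent flow $u_s$ fixes $\theta$ and moves $X$ to infinity. By \cite{DM}, $u_s\Gamma$ returns at arbitrarily large times to a compact set that does not depend on the flow. Take $\gamma=[u_s]$.

For each $K$, finitely many such $\gamma$ suffice. So $\mathsf M(r)=\sup_{|z|\le r}|X|$ satisfies
\[
 \mathsf M(r)\le K^{-1}\mathsf M(2Cr)+O(r^\infty).
\]
As $K$ is arbitrary, $X=O(|z|^\infty)$. Interpolating with the uniform bounds of Proposition~\ref{prop:flat} gives the same estimate for derivatives of order at most $m-c$.
\end{proof}

\begin{proposition}\label{prop:local}
Each projective hypersurface has a $C^{m-c}$ collar of the form \eqref{eq:model}. The zeros of $B$ are the levels. On each gap, $r(t)\theta$ with $r'/r=1/B$ is a chart of the homothety atlas.
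\end{proposition}
\begin{proof}
Fix a large $R$. For $t$ near $t_0$, pull $E$ back to the cylinder $S\times(-R,R)$ with parameter $t$. The result is a flat projective frame. This follows from Proposition~\ref{prop:flat} if $b(t)\ne0$, and from \eqref{eq:level} if $b(t)=0$.

The cylinder is simply connected, so the frame has a developing map $z_t$ to $V$. It is obtained by two integrations, of $\zeta$ and of a multiple of $\vartheta$. By Proposition~\ref{prop:upto}, $z_t$ may be taken $C^{m-c}$ in $(\theta,s,t)$, with $z_{t_0}$ the conjugacy to the linear action.

In the coordinate $z_t$, the maps \eqref{eq:cyl} are affine, with linear parts positive multiples of $\gamma$. For $R$ large they satisfy the defining relations. The multiples form a positive character, which is trivial. Since $H^1(\Gamma,V)=0$, there is a unique common fixed point, depending linearly on the translation parts. Subtract it. The generators now act linearly, and $z_t$ is unique up to a scalar.

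Pull back the linear vector fields of $\mathfrak{sl}(V)$ by $z_t$, evaluate them at $s=0$, and send $\partial_s$ to $b\,\partial_t$. By uniqueness, these $C^{m-c}$ fields are related to the linear ones along each whole cylinder. They therefore define a local action of $G$ near $\Sigma$. For $R$ large it agrees with the action of the generators. It commutes with the deck involution, again by uniqueness.

Choose $\operatorname{SO}(n)$-equivariant tubular coordinates for this action. The curve $\{e_1\}\times(-\epsilon,\epsilon)$ is a component of the fixed set of $\operatorname{SO}(n-1)$. It meets each level in the point $e_1$ and each gap in a ray of the linear model. Hence $H$ fixes it pointwise and $a_t$ preserves it. Let $B(t)\partial_t$ generate the flow of $a_t$ on this curve. The decomposition $G=\operatorname{SO}(n)Q$ gives \eqref{eq:model} and the last assertion.
\end{proof}

\section{Assembly}\label{sec:assembly}

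All but finitely many components of $W$ are gaps between two levels of one collar. After a further passage to finite index, $\Gamma$ preserves every component $\Omega$ of $W$ and each of its finitely many ends. Since $B$ vanishes at a level, $\int dt/B$ diverges there. By Proposition~\ref{prop:local}, each end is a punctured ball in $V$ or the exterior of a ball, possibly modulo $\pm I$. The action on it is linear.

\begin{lemma}\label{lem:ext}
If $\Omega$ has an exterior end, then it is equivariantly isomorphic to $V$, $V\setminus0$ or $(V\setminus0)/\{\pm I\}$.
\end{lemma}
\begin{proof}
Let $\phi$ parametrize the end by the exterior of a ball. The maps $\gamma^{-1}\phi\gamma$ are homotheties in charts and agree with $\phi$ near infinity. So they agree on the connected intersections of their domains.

Any two nonzero vectors are sent far away by a common element $[a_tg]$. The maps therefore glue to an equivariant map $\hat\phi:V\setminus0\to\Omega$. It has no identifications except those of $\phi$.

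Let $p\in\Omega$ be a frontier point of the image. A local inverse of $\hat\phi$ extends to a homothety chart $z$ on a small ball about $p$. We have $\hat\phi\circ z=\mathrm{id}$ on the connected set $\{z\ne0\}$. Hence $z(p)=0$, and $\hat\phi$ extends as a chart at the origin. This cannot happen in the antipodal case. The image of $V\setminus0$, or of $V$, is thus open and closed.
\end{proof}

\begin{lemma}\label{lem:tor}
If $\Omega$ has no exterior end, then after passing to finite index it is as in Theorem~\ref{thm:A}\textup{(3a)}, or $\Omega=M$ is a compact quotient of $V\setminus0$ by scalars, with the linear action.
\end{lemma}
\begin{proof}
Fill each end with its origin. This gives a closed homothety orbifold, with isotropy at most $\{\pm I\}$, on which $\Gamma$ acts and fixes the new points. By Selberg's lemma for the holonomy, it has a finite manifold cover. By Fried's theorem on closed similarity manifolds \cite{Fried}, its universal cover develops isomorphically onto $V$ or onto the complement of a point.

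In the second case the orbifold is $(V\setminus0)/\Lambda$ with $\Lambda<\R^\times$. Each $\gamma$ acts by $c_\gamma\gamma$, where $c$ is a character with values in $\R^\times/\Lambda$. This character is trivial on a finite-index subgroup. There are no fixed points, so nothing was filled, and $\Omega=M$.

In the first case the deck group consists of a lattice $L$ of translations, and possibly point reflections. The linear part of a lift of $\gamma$ is a multiple of $\gamma$ preserving $L$, so it is $\pm\gamma$. If reflections occur, choose the lift with sign $+$. Otherwise pass to the kernel of the sign. Then $\Gamma$ acts affinely on $V/L$. It preserves $L$, and has finite index in the stabilizer of $L$ because both are lattices in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Finite image gives (1). Otherwise carry out the construction above, and let $T$ be the union of the torus components of $W$. A gap is not such a component, so there are finitely many.

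The sets $Z$ and $T$ do not depend on $m$. Neither does the projective frame on $W$. Indeed, compare two such frames in the model of a component, pull back to $V\setminus0$, and apply (R1). So the homothety atlas does not depend on $m$. The same then holds for the local $G$-action near $Z$. On a gap it is the linear action about the unique fixed origin, and on a level it is the projective action. All these objects are $C^{m-c}$ for every $m$, hence $C^\infty$. The last paragraph of the proof of Proposition~\ref{prop:local} now gives $C^\infty$ collars.

The group $G$ acts on every hypersurface, and linearly on every component of $W\setminus T$. By uniqueness of the fixed origin, these actions agree with the local action near $Z$. They form a smooth action on $M\setminus T$ extending that of $\Gamma$. If $T$ is empty, this is (2).

If $T$ is nonempty, Lemma~\ref{lem:tor} and Proposition~\ref{prop:local} give (3a), (3b) and the assertion about $\Gamma$. Consider a component of $M\setminus T$ that is not a single hypersurface. It is a compact $G$-manifold with nonempty boundary, whose $\operatorname{SO}(n)$-orbit space is an interval. The principal orbit is $S$ or $\RP^{n-1}$. An endpoint is a boundary component, a linear fixed point, or a one-sided $\RP^{n-1}$. The fixed curve of $\operatorname{SO}(n-1)$ gives the form \eqref{eq:model} as before. This is the list in (3c).
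\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Part (i) is immediate. For (ii), note that $V\setminus0$, its quotients by scalars, and the flag varieties carry no invariant probability, by (R1) and induction to $G$. So $Z$ has empty interior, every component of $W$ is a torus component, and $Z$ consists of finitely many hypersurfaces.

On each component the density is a multiple of Haar measure, by ergodicity. In a collar it is a multiple of $r^n\,|dt/B|\,d\theta$. This is smooth and positive at $t=0$ only if $r^n$ vanishes there to first order. Thus $B'(0)=n$.

Finally let $M=\T^n$. An embedded $\RP^{n-1}$ would lift to $\R^n$, which is impossible. So every hypersurface is a sphere and every component of $T$ is a punctured torus. By van Kampen's theorem, $\pi_1(M)$ is the free product of one copy of $\Z^n$ for each component and a free group. Since it is abelian, there is one component and no hypersurface.
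\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BFH} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles}, arXiv:2105.14541.
\bibitem{BL} A.~Brown and H.~Lee, \emph{Positive entropy actions by higher-rank lattices}, arXiv:2409.05991.
\bibitem{BRHW22} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. 196 (2022).
\bibitem{BRHW23} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, \emph{Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. 19 (2023).
\bibitem{BRHW24} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, \emph{Boundary actions by higher-rank lattices}, arXiv:2405.16202.
\bibitem{CE} J.~Chaika and A.~Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).
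\bibitem{DM} S.~G.~Dani and G.~A.~Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).
\bibitem{dLS} M.~de la Salle, \emph{Strong property (T) for higher-rank lattices}, Acta Math. 223 (2019).
\bibitem{FL} R.~Feres and F.~Labourie, \emph{Topological superrigidity and Anosov actions of lattices}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).
\bibitem{Fisher} D.~Fisher, \emph{Rigidity, lattices and invariant measures beyond homogeneous dynamics}, arXiv:2111.14922.
\bibitem{FMar} D.~Fisher and G.~A.~Margulis, \emph{Local rigidity for cocycles}, Surv. Differ. Geom. VIII (2003).
\bibitem{FM} D.~Fisher and K.~Melnick, \emph{Smooth and analytic actions of $\SL(n,\R)$ and $\SL(n,\Z)$ on closed $n$-dimensional manifolds}, Kyoto J. Math. 64 (2024), 873--904.
\bibitem{Fried} D.~Fried, \emph{Closed similarity manifolds}, Comment. Math. Helv. 55 (1980).
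\bibitem{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, 1977.
\bibitem{Journe} J.-L.~Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoam. 4 (1988).
\bibitem{KL} A.~Katok and J.~Lewis, \emph{Global rigidity results for lattice actions on tori and new examples of volume-preserving actions}, Israel J. Math. 93 (1996).
\bibitem{Lee} H.~Lee, \emph{Global rigidity of actions by higher rank lattices with dominated splitting}, arXiv:2010.11874.
\bibitem{LM} H.~Lee and N.~Miller, \emph{Groups with Property (T) and the Zimmer program}, arXiv:2612.17293.
\bibitem{LMR} A.~Lubotzky, S.~Mozes and M.~S.~Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).
\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{RHW} F.~Rodriguez Hertz and Z.~Wang, \emph{Real-analytic actions of lattices in $\SL(n,\R)$ on compact $n$-manifolds}, arXiv:2611.27055.
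\bibitem{RHW2} F.~Rodriguez Hertz and Z.~Wang, \emph{Real-analytic actions of higher-rank lattices preserving an ergodic volume}, arXiv:2611.27557.
\bibitem{SV} R.~Spatzier and K.~Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. 37 (2024).
\bibitem{Steinberg} R.~Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968, \S6.
\bibitem{Stowe} D.~Stowe, \emph{The stationary set of a group action}, Proc. Amer. Math. Soc. 79 (1980).
\bibitem{Zimmer81} R.~J.~Zimmer, \emph{On the cohomology of ergodic actions of semisimple Lie groups and discrete subgroups}, Amer. J. Math. 103 (1981).
\bibitem{Zimmer} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\end{thebibliography}
\end{document}
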